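# Cutoff Phenomenon for the exclusion process in a ballistic random environment

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the exclusion process on a segment whose jump rates are given by an i.i.d. environment with a drift. We prove that cutoff holds in the whole ballistic regime, for any number of particles, which answers a question of Schmid. In the sub-ballistic regime, we locate the number of particles at which cutoff appears. Mixing takes place when the last particles and holes left behind by the mean profile, travelling at the speed of a single walker, reach their final positions.

## 1. Introduction

### 1.1. Model

The exclusion process in a random environment describes $k$ random walks on $[\![1,N]\!]$ which feel the same site disorder and cannot share a site. Let $(\omega_x)_{x\in\mathbb Z}$ be i.i.d. with law $\mathbb P$, and set $\rho_x=(1-\omega_x)/\omega_x$. A particle crosses the edge $\{x,x+1\}$ to the right at rate $p_x=\omega_x$ and to the left at rate $q_x=1-\omega_{x+1}$, provided that its target is an empty site of the segment.

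Define the potential $V$, up to a constant, and the weight of a configuration $\eta\in\{0,1\}^{[\![1,N]\!]}$ by
$$V(x+1)-V(x)=\log\frac{q_x}{p_x},\qquad w(\eta)=\exp\Big(-\sum_xV(x)\eta(x)\Big).\tag{1}$$
The process is reversible for the probability $\pi$ proportional to $w$ on configurations with $k$ particles. We consider a drift to the right, $\mathbb E\log\rho_0<0$. The strength of the traps is measured by the positive root $\lambda$ of $\mathbb E\rho_0^\lambda=1$, with $\lambda=\infty$ if there is none. The environment is *ballistic*, meaning that a single walk has positive speed, exactly when $\lambda>1$ (see [KKS]).

### 1.2. Mixing time and cutoff

For a fixed environment, let $P_t^\eta$ be the law at time $t$ of the process started at $\eta$, and set
$$d(t)=\max_\eta\|P_t^\eta-\pi\|_{\rm TV},\qquad T_{\rm mix}(\varepsilon)=\inf\{t\ge 0:d(t)\le\varepsilon\}.$$
Given a sequence $k=k_N$, there is *cutoff* if $T_{\rm mix}(\varepsilon)/T_{\rm mix}(1/4)\to1$ in $\mathbb P$-probability for every $\varepsilon\in(0,1)$. See [LP, Chapter 18] for background. An event holds *with high probability* if its $\mathbb P$-probability tends to one.

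### 1.3. Previous results

For a constant drift, the mixing time is of order $N$ [BBHM], and Labbé and Lacoin [LL] proved cutoff at the time when the hydrodynamic profile reaches equilibrium. Rameh [R] extended this picture to a class of zero-range processes. Cutoff has also been proved for inhomogeneous symmetric rates [Y, TY], which create no potential traps.

In a random environment with $k=1$, Gantert and Kochler [GK] showed that cutoff holds for $\lambda>1$ and fails for $\lambda<1$. Schmid [S] bounded the mixing time at positive density, and asked in [S, Section 1] whether the exclusion process has cutoff in the ballistic regime.

Lacoin and Yang [LY] proved a polynomial upper bound. Under the assumption of Section 2, they also showed that, with high probability,
$$T_{\rm mix}(1/4)\ge\max\Big(\frac N{16},\frac{\Lambda}{(\log N)^C}\Big),\qquad \Lambda:=N+N^{1/\lambda}+kN^{1/(2\lambda)},\tag{2}$$
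and predicted that $\Lambda$ has the correct exponent. Its last term reflects the fact that a half-filled trap only opposes half of its height to the flow (see also [JSI]). To our knowledge, Schmid's question was open for many particles even when $\omega_0$ is bounded below by a constant larger than $1/2$.

### 1.4. Our contribution

We answer Schmid's question positively, for every sequence $k_N$ (Theorem 2). For $\lambda<1$, we show that cutoff appears when $k$ crosses $N^{1/(2\lambda)}$ (Theorem 3).

The strategy comes from [R], which builds on [LL]. The bulk of the system follows a deterministic profile, and the few particles that the profile does not see are placed behind a wall and compared with a simpler system.

Two changes are needed here. The flow may be governed by a few random traps, so we replace the hydrodynamic limit by concentration around the quenched mean. A comparison with homogeneous rates would lose the constant, so we prove that the late particles travel as fast as one walker in the actual environment (Proposition 2). That proposition also supplies the a priori bound of order $(\log N)^C\Lambda$ that our argument needs. Its proof transports particles by censoring, an idea already used in [S, LY].

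## 2. Main results

**Assumption.** There is $\kappa>0$ such that $\omega_0\in[\kappa,1-\kappa]$ almost surely. Moreover $\mathbb E\log\rho_0<0$ and $1\le k\le N/2$.

Constants depend only on the law of $\omega_0$. We write $\mathbf P,\mathbf E$ for the dynamics in a fixed environment. Let $(\eta_t)$ start with all particles packed on the left, and set
$$h_t(x)=\sum_{y\le x}\eta_t(y),\qquad \bar h_t(x)=\mathbf E\,h_t(x).$$
The mean time that a single walk on $\mathbb Z$ needs to go from $x$ to $y\ge x$ is
$$M(x,y)=\sum_{z=x}^{y-1}\frac1{p_z}\sum_{z'\le z}e^{V(z)-V(z')}.\tag{3}$$
Let $m=\lceil(\log N)^{C_0}\sqrt\Lambda\rceil$, with $C_0$ a large constant. We say that the profile leaves $x$ at time $s(x)=\inf\{t\ge0:\bar h_t(x)\le2m\}$, and we set
$$T_{\rm part}=\max_{1\le x\le N-k}\big[s(x)+M(x,N-k)\big],\qquad T_{\rm eq}=\max(T_{\rm part},T_{\rm hole}).\tag{4}$$
Here $T_{\rm hole}$ is the same quantity, with the same $m$, for the holes. Read from right to left, they form an exclusion process with $N-k$ particles, rates $p_{N-x},q_{N-x}$ and potential $-V(N+1-x)$.

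**Theorem 1.** *For every $\varepsilon\in(0,1)$, with high probability,*
$$|T_{\rm mix}(\varepsilon)-T_{\rm eq}|\le\frac{CN}{(\log N)^2}+(\log N)^C\sqrt{\Lambda N^{1/\lambda}}.$$

Our main result follows from this estimate.

**Theorem 2.** *Assume $\lambda\in(1,\infty]$. For every sequence $k_N$ there is cutoff: $T_{\rm mix}(\varepsilon)/T_{\rm eq}\to1$ in probability for all $\varepsilon\in(0,1)$. Moreover, there is $C_1$ such that, if $k\le N^{1-1/(2\lambda)}(\log N)^{-C_1}$, then*
$$\frac{T_{\rm mix}(\varepsilon)}N\to\frac{1+\mathbb E\rho_0}{1-\mathbb E\rho_0}\quad\text{in probability.}$$

**Theorem 3.** *There is $C_1$ such that the following holds.*

1. *If $\lambda\le1$ and $k\ge N^{1/(2\lambda)}(\log N)^{C_1}$, there is cutoff at $T_{\rm eq}$.*
2. *If $\lambda<1$ and $k\le\min(N,N^{1/(2\lambda)})(\log N)^{-C_1}$, there is no cutoff:*
$$\lim_{\varepsilon\to0}\liminf_{N\to\infty}\mathbb P\big(T_{\rm mix}(\varepsilon)\ge2T_{\rm mix}(1/4)\big)=1.$$

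**Remark.** Let $k=N^{\beta+o(1)}$ with $\beta\in[0,1)$, $\lambda\ne1$ and $\beta\neq1/(2\lambda)$. Then cutoff holds if and only if $\lambda>1$ or $\beta>1/(2\lambda)$. We do not treat $\lambda=1$ below the threshold, the logarithmic neighbourhood of the threshold, or $\lambda\le1/2$ with $k$ within logarithmic factors of $N$. We also give no closed formula for $T_{\rm eq}$ at positive density.

### 2.1. Organisation of the paper

Section 3 collects the tools, and Section 4 proves the concentration of the profile. Section 5 derives the cutoff results from Proposition 2, which is proved in Section 6. Section 7 treats the absence of cutoff. Two proofs are postponed to the appendices, which are followed by a list of symbols.

## 3. Preliminaries

Throughout, $N$ is large, $\ell=\lceil(\log N)^2\rceil$ and $K=\log(1/\kappa)$, so that $V$ is $K$-Lipschitz. A quantity is *negligible* if it is at most $Ce^{-c\ell}$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible $\mathbf P$-probability. This property is stable under polynomially many intersections.

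### 3.1. Order, attractivity and censoring

Label the particles from the right, $X_1>X_2>\cdots$. A configuration is *ahead* of another if all its $X_j$ are at least as large, and "increasing" refers to this order.

The *cell* $(j,x)$ is *filled* if $X_j\ge x$. We give it two Poisson clocks, of rates $p_{x-1}$ and $q_{x-1}$. They move particle $j$ from $x-1$ to $x$ and from $x$ to $x-1$, whenever the move is possible. This coupling preserves the order. In particular, the probability that $\eta_t$ lies in an increasing event is non-decreasing in $t$.

To *censor* a cell is to ignore its clocks. To *close* an edge is to censor all its cells. The clocks of a cell perform heat-bath updates of a monotone spin system, so the inequality of Peres and Winkler applies after conditioning on the update times.

**Lemma 1** ([PW, Theorem 1.1])**.** *Start with all particles packed on the left, and censor deterministic cells during deterministic time intervals. Further censoring of this kind can only decrease the probability of an increasing event at a given time.*

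### 3.2. Typical environments

Define the depth of a site and the barrier of an interval by
$$D(x)=\sup_{y\ge x}V(y)-V(x),\qquad H(I)=\max_{x\le y\text{ in }I}\big(V(y)-V(x)\big).$$
Let $\nu=\min(\lambda,2)$. Set $L=\ell^2$ if $\lambda\le1$, and $L=\ell^{\lceil9\nu/(\nu-1)\rceil}$ if $\lambda>1$. Finally, let
$$e^u=N^{1/(2\lambda)}L^{2/\nu},\qquad \mathcal I=[\![-N,2N]\!],\qquad S=\{x\in\mathcal I:D(x)>u\}.$$

**Lemma 2.** *If $\lambda=\infty$ then $D\le K$. Otherwise,*
$$\mathbb P(D(x)>r)\le Ce^{-\lambda r}.\tag{5}$$
*With high probability, the potentials of the particles and of the holes both satisfy:*

- **(E1)** *$V(y)-V(x)\le-c(y-x)$ if $y-x\ge\ell$ and one of $x,y$ lies in $\mathcal I$;*
- **(E2)** *$D\le2u$ on $\mathcal I$, and $\sum_{x\in\mathcal I}e^{\nu D(x)}\le N\ell$;*
- **(E3)** *$H([\![z-L^2,z]\!])\le u$ for all $z\in S$.*

The proof is in Appendix B. From now on we fix such an environment. By (E1) and (E3), two sites of $S$ within distance $L^2$ are at distance less than $\ell$. Hence an interval of length $L^2$ contains at most $\ell$ sites of $S$.

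Error terms are expressed through
$$R(n)=R_0+\ell^CnN^{1/(2\lambda)},\qquad R_0=\begin{cases}CN/\ell&\text{if }\lambda>1,\\ \ell^CN^{1/\lambda}&\text{if }\lambda\le1,\end{cases}$$
where $C$ may increase from line to line.

Let $\Gamma=\sum_{z\in S}e^{D(z)}$. It vanishes if $\lambda=\infty$. By (E2), $\Gamma\le N\ell e^{-(\nu-1)u}$ if $1<\lambda<\infty$, and $\sum_{\mathcal I}e^{D}\le N\ell e^{2(1-\lambda)u}\le\ell^CN^{1/\lambda}$ if $\lambda\le1$. Thus, for any constant $C'$ and any interval $J\subset\mathcal I$,
$$\ell^{C'}\sum_{z\in J}e^{D(z)}\le\ell^{C'}\big(|J|e^u+\Gamma\big)\le R(|J|).\tag{6}$$
Splitting the inner sum of (3) at $z-\ell$ gives
$$M(x,y)\le C\ell\sum_{z=x-\ell}^ye^{D(z)},\quad\text{so}\quad M(x,y)\le R(y-x),\quad M(1,N)\le\ell^C\Lambda.\tag{7}$$

### 3.3. Local estimates

Consider $n$ particles on $[\![a,a']\!]\subset\mathcal I$, and let $z_j=a'-j+1$ be the largest possible value of $X_j$. A configuration is *$r$-packed* if $X_n\ge z_n-r$ and, when $n>r$, $X_{n-r}=z_{n-r}$. This event is increasing.

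If it fails, some particle has a hole at distance at least $r$ on its right. For $r\ge\ell$, exchanging the two multiplies the weight by at least $e^{cr}$. So, at equilibrium,
$$\text{the probability of not being $r$-packed is at most }CN^2e^{-cr}.\tag{8}$$

We shall use the following consequence.

**(P)** *Once the right-most particle has hit $a'$, it lies in $[\![a'-\ell,a']\!]$ w.o.p. at any given later time, even under censoring.*

Indeed, it stays ahead of a single stationary walk subject to the same censoring, to which (8) applies.

**Lemma 3** (One particle)**.** *Let $\tau$ be the hitting time of $y$ for a walk on $I=[\![x,y]\!]\subset\mathcal I$ started at $x$, and let $g=C\ell^2e^{H(I)}$. Then $\mathbf E\tau\le M(x,y)$, $\operatorname{Var}\tau\le g\,\mathbf E\tau$, and for $\delta\in(0,1]$,*
$$\mathbf P\big(\tau>(1+\delta)\mathbf E\tau+2g\ell/\delta\big)\le e^{-\ell}.$$

*Proof.* The mean is given by (3) restricted to $z'\ge x$. By the passage-time theorem for birth-and-death chains [K], $\tau$ is a sum of independent exponential variables, whose rates are the eigenvalues of the walk killed at $y$. If $f(y)=0$, then
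$$e^{-V(z)/2}|f(z)|\le\sum_{z\le z'<y}e^{(V(z')-V(z))/2}\,e^{-V(z')/2}|f(z'+1)-f(z')|.$$
By (E1), the kernel is bounded by a function of $z'-z$ whose sum is at most $C\ell e^{H(I)/2}$. Young's inequality shows that all the eigenvalues are at least $1/g$. This gives the variance bound. It also gives $\mathbf Ee^{\alpha\tau}\le e^{\alpha(1+\delta)\mathbf E\tau}$ for $\alpha=\delta/(2g)$, hence the tail bound. ∎

**Lemma 4** (Several particles)**.** *Consider the exclusion process on $I=[\![x,y]\!]\subset\mathcal I$, with $|I|\le L^2$ and any initial configuration.*

1. *After time $\ell^Ce^{H(I)}$, its distance to equilibrium is negligible.*
2. *Assume that $V(y)=\min_IV$, that $D\le2u'$ on $I$, and that there are more particles than sites of $I$ with $D>u'$. At any given time $t\ge\ell^Ce^{u'}$, the right-most particle lies in $[\![y-\ell,y]\!]$ w.o.p.*

The proof is in Appendix A. In the second statement, $u'=\max_ID$ is allowed for any positive number of particles, and $u'=u$ is allowed for $\ell+1$ particles.

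## 4. Concentration of the profile

The next statement takes the place of the hydrodynamic limit. Martingale estimates of this kind are classical for monotone growth models (see for instance [C]).

**Proposition 1.** *Let $1\le T\le N^C$. Then w.o.p. $|h_t(x)-\bar h_t(x)|\le\ell^2\sqrt T$ for all $x$ and all $t\le2T$.*

*Proof.* In this proof we drive the process with two clocks per edge. A ring at $\{x,x+1\}$ replaces $h(x)$ by
$$\max\big(h(x-1),h(x+1)-1\big)\quad\text{or}\quad\min\big(h(x-1)+1,h(x+1)\big).$$
The sup-distance between two height functions therefore never increases. Hence $G_r(\eta)=\mathbf E_\eta h_r(x)$ is $1$-Lipschitz for this distance.

Let $Z_i$ be the largest number of rings at one edge during $(i-1,i]$. It is independent of the past $\mathcal F_{i-1}$, and $\mathbf Ee^{Z_i}\le CN$. For an integer $t\geq1$, the difference $h_t(x)-\bar h_t(x)$ is the sum of the martingale increments
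$$\Delta_i=G_{t-i}(\eta_i)-\mathbf E[G_{t-i}(\eta_i)\mid\mathcal F_{i-1}],\qquad 1\le i\le t.$$
Comparing both terms with $G_{t-i}(\eta_{i-1})$ gives $|\Delta_i|\le Z_i+\mathbf EZ_i$. By Jensen's inequality, $\mathbf E[e^{|\Delta_i|/\log N}\mid\mathcal F_{i-1}]\le C$.

For $|\alpha|\le1$ we have $e^{\alpha y}\le1+\alpha y+\alpha^2e^{|y|}$, so $\mathbf E[e^{\alpha\Delta_i/\log N}\mid\mathcal F_{i-1}]\le e^{C\alpha^2}$. Taking $\alpha=\pm t^{-1/2}$ yields
$$\mathbf P\big(|h_t(x)-\bar h_t(x)|>\ell\sqrt t\log N\big)\le Ce^{-\ell}.$$
Take a union bound over $x$ and integer $t$. Between consecutive integer times, $\bar h$ changes by at most $2$, and w.o.p. $h$ changes by at most $\ell$. ∎

## 5. Proof of the lower and upper bounds on the mixing time

The late particles are controlled by the following result, proved in Section 6. The essential point is that $M(a,a')$ appears with coefficient one.

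**Proposition 2** (Travelling behind a wall)**.** *Consider $n\ge1$ particles on $J=[\![a,a']\!]\subset[\![1,N]\!]$, initially packed on the left. Suppose that each edge $\{x-1,x\}$ is closed until a deterministic time not exceeding $M(a,x)$. At any given time $t\ge M(a,a')+R(n)$, the configuration is $\ell$-packed w.o.p.*

Once packed, the system mixes quickly. Let $J_*$ be the set of sites of $[\![1,N]\!]$ in $(N-k-\ell^3,N-k+\ell^3]$, and let $t_{\rm loc}=\ell^Ce^{H(J_*)}$. By (6), $t_{\rm loc}\le R(1)$.

**Lemma 5.** *Up to a negligible term, $d(t+t_{\rm loc})\le\mathbf P(\eta_t\text{ is not }\ell\text{-packed})$.*

*Proof.* By attractivity, it suffices to show that the process started from an $\ell$-packed configuration $\zeta$ is at negligible distance from $\pi$ at time $t_{\rm loc}$.

There are at most $2^{2\ell}$ such configurations, and their weights are within a factor $e^{C\ell^2}$ of each other. So (8) gives $\pi(\zeta)\ge e^{-C\ell^2}$. By (8) and reversibility, the stationary process visits a configuration which is not $\ell^3$-packed before $t_{\rm loc}$ with probability at most $N^Ce^{-c\ell^3}$. Dividing by $\pi(\zeta)$, this is also negligible when starting from $\zeta$.

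The process therefore coincides w.o.p. with the exclusion process on $J_*$. We conclude by Lemma 4.1 and (8). ∎

By Proposition 2 and (7), we can choose $t_*\le\ell^C\Lambda$ such that $\eta_{t_*}$ is $\ell$-packed w.o.p., and $t_*\ge M(1,N)+R(k)$ for both the particles and the holes. We fix $C_0$ so that $m\ge\ell^2\sqrt{t_*}$. Proposition 1 then gives, w.o.p.,
$$|h_t(x)-\bar h_t(x)|\le m\qquad\text{for all }x\text{ and all }t\le2t_*.\tag{9}$$
An $\ell$-packed configuration has at most $\ell$ particles in $[\![1,N-k]\!]$, and equally many holes in the last $k$ sites. Hence $s(x)\le t_*$ for all $x\le N-k$, and likewise for the holes.

### 5.1. Lower bound

Fix $x\le N-k$. If $s(x)>0$, then $\bar h_{s(x)}(x)=2m$, so $h_{s(x)}(x)\ge m>\ell$ w.o.p. by (9). In all cases, $T_{\rm mix}(\varepsilon)\ge s(x)$ by (8), and w.o.p. the left-most particle lies in $[\![1,x]\!]$ at time $s(x)$.

Let $y=N-k-\ell$. If $x\ge y$, then $M(x,N-k)\le R(\ell)$, and the previous bound suffices.

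If $x<y$, couple the left-most particle after time $s(x)$ so that it stays behind a single walk started at $x$ and reflected at $1$. Let $\tau$ be the time this walk needs to hit $y$. Removing the terms $z'\le0$ from (3) and using (E1),
$$\mathbf E\tau\ge M(x,y)-M(1,\ell+1)-C\ge M(x,N-k)-R(\ell).$$
The variance of $\tau$ is at most that of the passage time from $1$ to $y$. By Lemma 3, (E2) and (7), it is at most $\ell^CN^{1/\lambda}\Lambda$. Chebyshev's inequality gives $\tau>M(x,N-k)-R(m)$ with probability tending to one. Before the walk hits $y$, the configuration is not $\ell$-packed.

In both cases $T_{\rm mix}(\varepsilon)\ge s(x)+M(x,N-k)-R(m)$. The same argument applies to the holes, so
$$T_{\rm mix}(\varepsilon)\ge T_{\rm eq}-R(m).\tag{10}$$

### 5.2. Upper bound

Set
$$n=\min(k,N-k,3m),\qquad s_0=\max_{x\le N-k}\big[s(x)-M(1,x)\big]\in[0,t_*],$$
so that $T_{\rm part}=s_0+M(1,N-k)$.

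At time $s_0$, start an auxiliary process on $[\![1,N-k]\!]$ with $n$ particles packed on the left. For $x>n$, keep its edge $\{x-1,x\}$ closed until time $s_0+M(1,x)$, which is at least $s(x)$. Drive it with the clocks of the $n$ left-most particles of $\eta$.

On the event (9), we have $h_t(x)\le n$ whenever $t\le2t_*$ and the edge $\{x-1,x\}$ is open. The other particles of $\eta$ thus never block a jump across an open edge. Moreover, all the edges to the left of an auxiliary particle are open. It follows that the $n$ left-most particles of $\eta$ stay ahead of the auxiliary ones.

Apply Proposition 2 at time $T_{\rm part}+R(n)\le2t_*$. W.o.p., the left-most particle of $\eta$ is then at a position at least $N-k+1-n-\ell$. By monotonicity in time, this also holds at any given later time. Combining this with the same bound for the holes, $\eta$ is w.o.p. $(n+\ell)$-packed at time $T_{\rm eq}+R(m)$.

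At that time, close all edges outside $(N-k-n-\ell,N-k+n+\ell]$. This interval has at most $8m$ sites. By attractivity, Proposition 2 and (7), the censored process is w.o.p. $\ell$-packed after a further time $R(m)$. Lemmas 1 and 5 give
$$T_{\rm mix}(\varepsilon)\le T_{\rm eq}+R(m).\tag{11}$$

### 5.3. Proof of Theorems 1, 2 and 3.1

Theorem 1 is (10) and (11). By (2), the error in Theorem 1 divided by $T_{\rm mix}(1/4)$ is at most
$$C/\ell+\ell^C\sqrt{N^{1/\lambda}/\Lambda}.$$
This tends to zero when $\lambda>1$, because $\Lambda\ge N$. It also tends to zero when $k\ge N^{1/(2\lambda)}(\log N)^{C_1}$ with $C_1$ large. Both cutoff statements follow.

In the last case of Theorem 2, $R(k)=o(N)$. Proposition 2 and Lemma 5 give $T_{\rm mix}(\varepsilon)\le M(1,N)+o(N)$, while $T_{\rm eq}\ge M(1,N-k)$. The term $(z,z')$ of (3) equals $(1+\rho_{z'})\rho_{z'+1}\cdots\rho_z$. Since $k=o(N)$, the ergodic theorem shows that both bounds are equivalent to $N(1+\mathbb E\rho_0)/(1-\mathbb E\rho_0)$. ∎

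## 6. Evolution of the left-most particles

We prove Proposition 2. The particles follow a deterministic timetable which keeps them apart. Each one crosses ordinary stretches alone, and is helped out of deep traps by the $\ell$ particles behind it.

### 6.1. Tasks

A *task* consists of consecutive labels $j',\dots,j''$, a window $[\![x,y]\!]$ with $y\le a'$, a starting time, a later deadline, and a *goal*, which is a set of cells with these labels.

Its *local process* $Y$ is the uncensored exclusion process on the window with these labels. It starts packed on the left at the starting time, and uses the same clocks as the original process. The task *succeeds* if $Y$ fills the goal at the deadline.

A finite family of tasks is *admissible* if each task satisfies two conditions at its starting time:

- the edges of $J$ in its window are open;
- the goals whose deadlines have been reached imply, for a configuration on $J$, that $X_{j''}\ge x$ and, if $j'>1$, that $X_{j'-1}>y$.

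**Lemma 6.** *For an admissible family and a time $t$ after all the deadlines, the probability that every goal is filled at time $t$ is at least the probability that every task succeeds.*

*Proof.* Let $\tilde X$ be the process in which, in addition, each goal is censored from its deadline on. By Lemma 1, it suffices to show that $\tilde X$ fills every goal at its deadline when all the tasks succeed.

Argue by induction on the deadlines. While a task is running, all the goals censored so far are filled. Their censoring thus suppresses only left jumps. Moreover $\tilde X_{j''}\ge x$ and $\tilde X_{j'-1}>y$ throughout.

Initially $\tilde X_j\ge Y_j$ for $j'\le j\le j''$. Suppose that this order holds and that $\tilde X_j=Y_j$. If $Y_j$ jumps to the right, the target is free for $\tilde X_j$, which jumps too. If $\tilde X_j$ jumps to the left, its target lies in the window and is free for $Y_j$, which jumps too. The order therefore persists until the deadline. ∎

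### 6.2. Choice of the tasks

Let $y_b$ minimise $V$ on $(-\infty,a+bL+\ell]$. By (E1), $y_b>a+bL$. Set $x_b=y_b-\ell$, and note that $x_b\le a$ for $b\le0$.

Let $D_b$ be the maximum of $D$ on $[\![x_{b-1}-\ell,y_b]\!]$. Call $b$ *deep* if $D_b>u$, and *shallow* otherwise. A site belongs to at most two of these intervals, so there are at most $2|S|\le2\Gamma e^{-u}$ deep indices. Define
$$t_b=(1+\ell^{-3})M(y_{b-1},y_b)+\ell^7e^{D_b}\le\ell^Ce^{D_b}.$$
By (7), $M(x_{b-1},y_{b-1})\le C\ell^2e^{D_b}$. Hence Lemma 3 with $\delta=\ell^{-3}$ and (P) show that a walk on $[\![x_{b-1},y_b]\!]$ lies in $[\![x_b,y_b]\!]$ at time $t_b$ w.o.p.

Fix $\theta=\ell^Ce^u\ge L^5e^u$, larger than every shallow $t_b$ and than the times of Lemma 4 when $H(I)\le u$ or $u'=u$.

Recall that $z_j=a'-j+1$, and let $b_j$ be the largest $b$ with $y_b\le z_j-\ell$. Then $b_j\ge-1$, and $b_j-b_{j'}\in\{0,1\}$ for $0\le j'-j\le\ell$.

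**Travel task $(j,b)$, for $1\le b\le b_j$.** Put $i=1$ if $b$ is shallow, and $i=\min(\ell+1,n-j+1)$ if $b$ is deep. The labels are $j,\dots,j+i-1$, the window is $[\![x_{b-i},y_b]\!]$, and the goal is $X_j\ge x_b$. Its *predecessors* are $(j+i-1,b-i)$ if $b-i\ge1$, and $(j-1,b+1)$ if $j>1$.

**Parking task $(j,b_j+1)$.** Put $j'=\max(1,j-\ell)$. The labels are $j',\dots,j$, and the window is $[\![x_{b_j},z_{j'}]\!]$, of length at most $2L$. The goal is $X_j\ge z_j-\ell$ together with $X_{j-\ell}\ge z_{j-\ell}$ if $j>\ell$. Its predecessors are $(j,b_j)$ if $b_j\ge1$, and the parking task of $j-1$ if $j>1$.

The goals of the predecessors imply the second admissibility condition. Indeed, the goal of $(j-1,b+1)$ forces $X_{j-1}>y_b$, whether it is a travel task or a parking task. If $j'>1$, the parking goal of $j-1$ forces $X_{j'-1}>z_{j'}$. The conditions at the left ends of the windows are immediate.

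The durations are as follows.

| Task | Duration |
|---|---|
| Travel, $b$ shallow | $t_b$ |
| Travel, $b$ deep and $i=\ell+1$ | $\theta$ |
| Any other task, called *slow* | $\ell^C\exp(\max_{\rm window}D)$ |

Every window has length at most $L^2$. Each task succeeds w.o.p.: shallow travel by the choice of $t_b$, deep travel by Lemma 4.2, and parking by Lemma 4.1 and (8).

There are at most $n+2\ell|S|$ slow tasks, and a site belongs to at most $L^2$ of their windows. By (6), their total duration is at most $\ell^C(ne^u+\Gamma)\le R(n)$.

### 6.3. Choice of the deadlines

For $b\ge0$, let $\varphi_b=(\ell+1)\theta$ if one of $b,\dots,b+\ell$ is deep, and $\varphi_b=t_b$ otherwise. Set
$$\Phi(b)=\varphi_0+\dots+\varphi_b,\qquad\theta'=\sum_{b\text{ deep}}t_b,\qquad T_0(j,b)=\theta'+\Phi(b)+j(\ell+2)\theta.$$
The deadline of a task $\mathsf a$ is $T_0(\mathsf a)$ plus the durations of all slow tasks $\mathsf a'$ with $T_0(\mathsf a')\le T_0(\mathsf a)$. In other words, the timetable pauses for each slow task. The starting time is the deadline minus the duration.

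*Predecessors finish in time.* We have
$$T_0(j,b)-T_0(j-1,b+1)\ge\theta,\qquad T_0(j,b)-T_0(j,b-1)=\varphi_b>0,$$
and $\varphi_b\ge t_b$ for shallow $b$. For a deep travel task with $b-i\ge1$,
$$T_0(j,b)-T_0(j+i-1,b-i)=i(\ell+1)\theta-(i-1)(\ell+2)\theta\ge\theta.$$
So $T_0$ increases strictly from a predecessor to its task, and by at least the duration when the task is not slow. For a slow task, the pause provides the duration.

*The edges are open.* The window of $(j,b)$ ends before $y_{b+1}$. Its starting time is at least
$$T_0(j,b)-\theta\ge\theta'+\Phi(b+1)\ge t_0+\dots+t_{b+1}\ge M(a,y_{b+1}).$$
The family is thus admissible.

*The last deadline.* By (6), the terms $\theta'$, $n(\ell+2)\theta$ and $2|S|(\ell+1)^2\theta$ are all at most $R(n)$. Since $y_{-1}>a-L$ and $y_{b_1+1}\le a'+L$, (7) shows that the last deadline is at most
$$M(a,a')+\ell^{-3}M(1,N)+\ell^7\sum_{b=0}^{b_1+1}e^{D_b}+R(n).$$
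If $\lambda\le1$, the two middle terms are at most $\ell^CN^{1/\lambda}$. If $\lambda>1$, then $M(1,N)\le CN\ell^2$ by (7) and (E2), and Hölder's inequality gives
$$\sum_be^{D_b}\le(2N/L)^{1-1/\nu}(2N\ell)^{1/\nu}\le2N\ell^{-8}.$$
In both cases the last deadline is at most $M(a,a')+R(n)$.

The parking goal of particle $n$ says that the configuration is $\ell$-packed. There are polynomially many tasks, so Lemma 6 proves Proposition 2. ∎

## 7. Absence of cutoff

We prove Theorem 3.2, so $\lambda<1$. Write $O_{\mathbb P}(1)$ for a tight sequence of functions of the environment, and $T_{\rm rel}$ for the inverse spectral gap. We show that
$$N^{1/\lambda}/T_{\rm rel}=O_{\mathbb P}(1),\qquad T_{\rm mix}(1/4)/N^{1/\lambda}=O_{\mathbb P}(1).\tag{12}$$
The theorem then follows from the standard bound $T_{\rm mix}(\varepsilon)\ge T_{\rm rel}\log\frac1{2\varepsilon}$ [LP].

Let $W$ be the random walk with $W(0)=0$ and $W(x+1)-W(x)=\log\rho_x$. Over any interval, the increments of $V$ and $W$ differ by at most $K$.

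### 7.1. The relaxation time

Choose $x<y$ in $[\![1,N/4]\!]$ realising $H=H([\![1,N/4]\!])$. The event $\{X_k\le y\}$ has $\pi$-probability at most $1/2$ by (8). The stationary flow out of it is at most
$$\pi(X_k=y)\le e^{-H}\pi(X_k=x).$$
Hence $T_{\rm rel}\ge e^H/2$.

The increments of $W$ are bounded. By optional stopping for $e^{\lambda W}$, an excursion between strict descending ladder times has height larger than $r$ with probability at least $ce^{-\lambda r}$. These excursions are i.i.d., and with high probability at least $cN$ of them fit in $[\![1,N/4]\!]$. This proves the first half of (12).

### 7.2. Leaving a trap without logarithmic loss

Let $A(z)=\kappa^{-1}\sum_{z'\ge z}e^{V(z')-V(z)}$. By (E1), $A(z)\le C\ell e^{D(z)}$.

Consider a slow travel task with window $I=[\![x,y]\!]$ and $i\le\ell$ particles. Let $\sigma$ be $\theta$ plus the sum of $A(z)$ over $z\in S\cap I$, with the $i-1$ largest terms removed. Note that $\sum_{I\setminus S}A\le\theta$.

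**Lemma 7.** *If this task is given duration $t$, it fails with probability at most $2e^{-ct/\sigma}$ plus a negligible term.*

*Proof.* If $i=1$, the mean hitting time of $y$ is at most $\sum_IA\le\sigma$ from any site. Markov's inequality, iterated, and (P) conclude.

Let $i\ge2$, relabel the particles $1,\dots,i$, and set $z_*=\max(S\cap I)$. All of them start in $[\![x,z_*]\!]$. By Lemma 1 we may censor the local process in rounds of two stages:

- for a time $\theta$, only the edges of $[\![x,z_*]\!]$ are open;
- for a time $C\sigma$, only particle $1$ moves.

By (E3) and Lemma 4.1, the first stage brings the particles of $[\![x,z_*]\!]$ to equilibrium, up to a negligible error.

For $z\le z_*$, put
$$v_z=e^{-V(z)}\sum_{z_*\le z'<y}p_{z'}^{-1}e^{V(z')}\le A(z),\qquad U=\sum_{X_2<z\le z_*}v_z.$$
With $X_2$ frozen, the mean time for particle $1$ to hit $y$ is at most $\theta+U$. Indeed, every other term in the formula for this mean is at most $e^u/\kappa$, by (E3) or by the choice of $z_*$.

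We claim that $\mathbf EU\le C\sigma$ under the equilibrium of the first stage. We may assume $z_*<y$, since otherwise $U=0$. Let $Z_r$ be the $r$-th elementary symmetric polynomial of $(v_z)_{x\le z\le z_*}$. A set of $r\ge i$ sites contains one outside any prescribed $i-1$ sites. Hence $Z_r\le\sigma Z_{r-1}$.

If particle $1$ is beyond $z_*$, then $\mathbf EU=Z_i/Z_{i-1}\le\sigma$. Otherwise, let $U_2=\sum_{X_2<z<z'\le z_*}v_zv_{z'}$. Then
$$\mathbf E[U_2/U]=Z_{i+1}/Z_i\le\sigma.$$
Neighbouring weights have ratio at least $\kappa$. Therefore $2U_2=\sum_zv_z(U-v_z)\ge\frac\kappa{1+\kappa}U^2$, unless $X_2=z_*-1$. In that case $U\le A(z_*)\le\theta$, because $D(z_*)\le u+K$. The claim follows.

Given the past, particle $1$ thus hits $y$ during each round with probability at least $1/2$. We conclude by (P). ∎

**Lemma 8.** *Fix $\gamma\in(\lambda,1)$. The sum $G=\sum(\sigma N^{-1/\lambda})^\gamma$ over the slow travel tasks is $O_{\mathbb P}(1)$.*

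*Proof.* We use the subadditivity of $r\mapsto r^\gamma$. By (E2) there are at most $2\ell|S|\le\ell^C\sqrt N$ tasks, so the terms $\theta$ contribute at most $\ell^CN^{1/2-\gamma/(2\lambda)}\to0$.

For a given deep $b$, the sites of $S$ involved are at mutual distance less than $\ell$. The $r$-th largest value of $A$ among them is counted for at most $r$ values of $i$. Each site is involved for at most two indices $b$.

Let $B(z)=\sum_{z'\ge z}e^{W(z')-W(z)}$, which is comparable to $A(z)$, and let $B_{z,r}=\min(B(z),B(z+r))$. It remains to show that
$$\sum_{z\in\mathcal I}\ \sum_{0\le r<\ell}B_{z,r}^\gamma\mathbf 1_{\{B_{z,r}\ge ce^u\}}=N^{\gamma/\lambda}O_{\mathbb P}(1).\tag{13}$$

We first recall the classical bound $\mathbb P(B(0)>t)\le Ct^{-\lambda}$. The walk $(W(z))_{z\ge0}$ reaches a level $r\ge0$ with probability at most $e^{-\lambda r}$. Once in a unit interval, it spends a bounded mean time there. Thus $\mathbb E[B(0);\sup_{z\ge0} W(z)\le\log t]\le Ct^{1-\lambda}$, and Markov's inequality gives the bound.

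Next write $B(0)=B'+e^{W(r)}B(r)$, where $B(r)$ is independent of $(B',W(r))$. Then
$$\mathbb P(B_{0,r}>t)\le Ct^{-2\lambda}+Ct^{-\lambda}\,\mathbb E\min(1,e^{\lambda W(r)})\le Ct^{-2\lambda}+Ct^{-\lambda}e^{-cr},$$
since $\mathbb E\rho_0^{\lambda/2}<1$. For $t\ge ce^u$, the sum of these bounds over $r<\ell$ is at most $Ct^{-\lambda}$.

The terms of (13) with $B_{z,r}\le QN^{1/\lambda}$ therefore have total mean at most $CQ^{\gamma-\lambda}N^{\gamma/\lambda}$. The probability that any other term is present is at most $CQ^{-\lambda}$. This proves (13). ∎

### 7.3. The mixing time

Use the timetable of Section 6 with $J=[\![1,N]\!]$ and $n=k$. No edge is closed, so we may take $\theta'=0$. Give each slow travel task the duration $QN^{1/\lambda}(\sigma N^{-1/\lambda})^\gamma$.

These durations add up to $QGN^{1/\lambda}$. By Lemma 7 and the inequality $e^{-r}\le Cr^{-\gamma/(1-\gamma)}$, the failure probabilities add up to at most $CGQ^{-\gamma/(1-\gamma)}+o(1)$. By Lemma 8, this is below $1/8$ for some $Q=O_{\mathbb P}(1)$.

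The other contributions are $o(N^{1/\lambda})$ in probability when $C_1$ is large:

- $\Phi(b_1+1)\le\ell^C\sum_{\mathcal I}\min(e^D,e^u)\le\ell^CNe^{(1-\lambda)u}$, by (E2).
- $k(\ell+2)\theta\le\ell^CkN^{1/(2\lambda)}$.
- The parking tasks and $t_{\rm loc}$ take at most $\ell^C\sum_{z=N-k-L^2}^Ne^{D(z)}$. By (5) and truncation, this is $\ell^C(k+L^2)^{1/\lambda}O_{\mathbb P}(1)$.

Lemmas 6 and 5 give the second half of (12). ∎

## Appendix A. Proof of Lemma 4

Let $\eta^{x,y}$ be $\eta$ with the contents of $x$ and $y$ exchanged. For $x<y$ in $I$, set
$$\mathcal E_{x,y}(f)=\sum_{\eta:\ \eta(x)=1,\ \eta(y)=0}\min\big(w(\eta),w(\eta^{x,y})\big)\big(f(\eta^{x,y})-f(\eta)\big)^2.$$
Let $\mathcal E$ be the Dirichlet form of the process with respect to the weights $w$. In $\mathcal E$, the conductance of a transition is at least $\kappa$ times the weight of either endpoint. We need a moving particle lemma; see [Q] for bounded site disorder.

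**Lemma 9.** *Let $\mu$ be non-increasing and $K$-Lipschitz on $[\![x,y]\!]\subset I$. Assume that $|V-\mu|\le u'$ on this interval, $V(x)\ge\mu(x)$ and $V(y)\le\mu(y)$. Then $\mathcal E_{x,y}\le\ell^Ce^{u'}\mathcal E$.*

*Proof.* **Three sites.** Let $x'<z<y'$, with $V(z)$ within $2K$ of the interval between $V(x')$ and $V(y')$. Realise the exchange of $x'$ and $y'$ through $\eta^{x',z}$ if $z$ is empty, and through $\eta^{z,y'}$ otherwise. The intermediate weight is at least $e^{-2K}\min(w(\eta),w(\eta^{x',y'}))$, and each transition is used at most once. Thus
$$\mathcal E_{x',y'}\le2e^{2K}(\mathcal E_{x',z}+\mathcal E_{z,y'}).\tag{14}$$

**Bisection.** Mark $x$, $y$ and all the sites between them where $|V-\mu|\le K$. Since $\mu$ is non-increasing, any three marked sites $x'<z<y'$ satisfy $V(y')-2K\le V(z)\le V(x')+2K$. Bisect the list of marked sites repeatedly, using (14). At the cost of a factor $|I|^C$, we are reduced to consecutive marked sites $x'<y'$.

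The case $y'=x'+1$ is immediate. Otherwise $V-\mu$, being $2K$-Lipschitz, has constant sign strictly between $x'$ and $y'$.

**Positive sign.** Here $-K\le V-\mu\le u'$ on $[\![x',y']\!]$ and $V(y')\le\mu(y')+K$. So, for $x'\le z\le z'\le y'$,
$$V(z')-V(z)\le u'+K,\qquad V(y')-V(z)\le2K.$$
Let $x'=s_1<\dots<s_r$ be the particles of $\eta$ in this interval, and let $s_{r+1}=y'$. By nearest-neighbour jumps, move $s_r$ to $s_{r+1}$, then $s_{r-1}$ to $s_r$, and so on. The intermediate configurations have the form
$$\eta-\delta_{s_j}+\delta_z-\delta_{s_{j+1}}+\delta_{y'},\qquad s_j\le z\le s_{j+1}.$$
Their weights are at least $e^{-u'-3K}w(\eta)$. The path has length at most $|I|$, and a transition together with $(s_j,s_{j+1})$ determines $\eta$. The Cauchy–Schwarz inequality gives $\mathcal E_{x',y'}\le C|I|^3e^{u'}\mathcal E$.

**Negative sign.** This reduces to the previous case by exchanging particles and holes and reflecting space. ∎

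*Proof of Lemma 4.1.* We first show that $\mathcal E_{x,y}\le\ell^Ce^{H(I)}\mathcal E$ for all $x<y$ in $I$. If $V(x)\ge V(y)$, apply Lemma 9 with $\mu(z)=\max(V(y),\min_{[\![x,z]\!]}V)$. If $V(x)<V(y)$, apply its mirror image with $\mu\equiv V(x)$. In both cases $|V-\mu|\le H(I)$.

Next, with $Z=\sum_\eta w(\eta)$, we have the exchange inequality
$$Z\operatorname{Var}f\le\sum_{x<y}\mathcal E_{x,y}(f).\tag{15}$$
Such inequalities are known in much greater generality [AOR]. Here is a short proof, based on the encoding of [JS].

Group the pairs $(\eta,\zeta)$ according to $\chi=\eta+\zeta$, and let $\mathcal C_\chi$ be the set of possible $\eta$. The product $w(\eta)w(\chi-\eta)$ is constant on $\mathcal C_\chi$. Suppose that $\chi$ equals $1$ at $2r$ sites. Join $\eta$ to $\chi-\eta$ by $r$ exchanges, ordering the departure sites and the arrival sites uniformly at random.

If $\eta$ is uniform on $\mathcal C_\chi$, then by symmetry each step is uniform among the $r^2|\mathcal C_\chi|$ ordered pairs $\xi\sim\xi'$ of $\mathcal C_\chi$ which differ by one exchange. The Cauchy–Schwarz inequality gives
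$$\sum_{\eta\in\mathcal C_\chi}\big(f(\eta)-f(\chi-\eta)\big)^2\le\sum_{\xi\sim\xi'}\big(f(\xi)-f(\xi')\big)^2.$$
Multiply by $w(\xi)w(\chi-\xi)=w(\xi')w(\chi-\xi')$ and sum over $\chi$. Each pair $(\xi,\xi')$ receives a total coefficient at most $Z\min(w(\xi),w(\xi'))$, which proves (15).

The relaxation time is therefore at most $\ell^Ce^{H(I)}$. Since $\log(Z/w(\eta))\le C|I|^2$ for every $\eta$, the usual $L^2$ bound concludes. ∎

*Proof of Lemma 4.2.* Let $\mu=\max(V+D-u',V(y))$. The function $V+D$ is non-increasing and $K$-Lipschitz, hence so is $\mu$. Since $V\ge V(y)$ and $0\le D\le2u'$ on $I$, we have $|V-\mu|\le u'$. Moreover $V(z)\ge\mu(z)$ whenever $D(z)\le u'$.

Let $f$ vanish when $y$ is occupied. Any configuration $\eta$ with $y$ empty has a particle at a site $z$ with $D(z)\le u'$, and $w(\eta)\le w(\eta^{z,y})$. By Lemma 9,
$$\sum_\eta w(\eta)f(\eta)^2\le\sum_{z<y:\ D(z)\le u'}\mathcal E_{z,y}(f)\le\ell^Ce^{u'}\mathcal E(f).$$
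This bounds from below the principal eigenvalue of the process killed when $y$ becomes occupied. Starting from $\eta$, the probability that $y$ stays empty until time $t$ is thus at most $(Z/w(\eta))^{1/2}\exp(-t\ell^{-C}e^{-u'})$. We conclude by (P). ∎

## Appendix B. Proof of Lemma 2

For $x\le y$,
$$V(y)-V(x)=\sum_{z=x}^{y-1}\log\rho_z+\log\frac{1-\omega_y}{1-\omega_x}.$$
The increments of $V$ are thus within $K$ of those of the random walk $W$ of Section 7. For the holes, the same holds with $-W(N+1-x)$, whose increments have the same law. It suffices to treat the particles.

Property (E1) follows from Hoeffding's inequality and a union bound. If $\lambda=\infty$, then $W$ is non-increasing, so $D\le K$, $S$ is empty, and the rest is immediate.

If $\lambda<\infty$, Doob's inequality for the martingale $e^{\lambda W}$ gives (5). Hence $\mathbb P(\max_{\mathcal I}D>2u)\le CNe^{-2\lambda u}\to0$. Also $\mathbb E[e^{\nu D(x)};D(x)\le2u]\le C\log N$, and Markov's inequality gives (E2).

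If (E3) fails, there are $z\in\mathcal I$ and $x\in[\![z-L^2,z]\!]$ such that
$$\max_{x\le y\le z}W(y)-W(x)>u-K\qquad\text{and}\qquad\sup_{y\ge z}W(y)-W(z)>u-K.$$
For fixed $x$ and $z$, these two events are independent. The total probability is at most $CNL^2e^{-2\lambda u}\le CL^{-2}$. ∎

## List of symbols

| Symbol | Meaning |
|---|---|
| $V$, $w$, $\pi$ | Potential, weight, equilibrium measure |
| $\lambda$, $\Lambda$ | Trap exponent, time scale in (2) |
| $h_t$, $\bar h_t$ | Height function and its quenched mean |
| $M(x,y)$ | Mean travel time of one walker |
| $m$, $s(x)$ | Resolution of the profile, time at which it leaves $x$ |
| $T_{\rm eq}$ | Cutoff time, defined in (4) |
| $\ell$, $L$ | Polylogarithmic lengths |
| $D$, $H$ | Depth of a site, barrier of an interval |
| $u$, $S$, $\Gamma$ | Depth threshold, sites deeper than $u$, and $\sum_Se^D$ |
| $R(n)$ | Error term for $n$ particles |

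## References

[AOR] N. Anari, S. Oveis Gharan, A. Rezaei. Monte Carlo Markov chain algorithms for sampling strongly Rayleigh distributions and determinantal point processes. *COLT*, 2016.

[BBHM] I. Benjamini, N. Berger, C. Hoffman, E. Mossel. Mixing times of the biased card shuffling and the asymmetric exclusion process. *Trans. Amer. Math. Soc.* 357, 2005.

[C] S. Chatterjee. Superconcentration in surface growth. *Random Structures Algorithms* 62, 2023.

[GK] N. Gantert, T. Kochler. Cutoff and mixing time for transient random walks in random environments. *ALEA* 10, 2013.

[JS] M. Jerrum, A. Sinclair. Approximating the permanent. *SIAM J. Comput.* 18, 1989.

[JSI] R. Juhász, L. Santen, F. Iglói. Partially asymmetric exclusion processes with sitewise disorder. *Phys. Rev. E* 74, 2006.

[K] J. Keilson. *Markov Chain Models: Rarity and Exponentiality.* Springer, 1979.

[KKS] H. Kesten, M. Kozlov, F. Spitzer. A limit law for random walk in a random environment. *Compositio Math.* 30, 1975.

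[LL] C. Labbé, H. Lacoin. Cutoff phenomenon for the asymmetric simple exclusion process and the biased card shuffling. *Ann. Probab.* 47, 2019.

[LP] D. Levin, Y. Peres. *Markov Chains and Mixing Times*, second edition. AMS, 2017.

[LY] H. Lacoin, S. Yang. Mixing time for the asymmetric simple exclusion process in a random environment. *Ann. Appl. Probab.* 34, 2024.

[PW] Y. Peres, P. Winkler. Can extra updates delay mixing? *Comm. Math. Phys.* 323, 2013.

[Q] J. Quastel. Bulk diffusion in a system with site disorder. *Ann. Probab.* 34, 2006.

[R] O. Rameh. Cutoff phenomenon for asymmetric zero range process with monotone rates. arXiv:2410.05220.

[S] D. Schmid. Mixing times for the simple exclusion process in ballistic random environment. *Electron. J. Probab.* 24, 2019.

[TY] P. Tang, S. Yang. Cutoff of the interchange process with inhomogeneous conductances. arXiv:2611.36779.

[Y] S. Yang. Cutoff of the simple exclusion process with inhomogeneous conductances. arXiv:2409.16337.
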